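\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sch}{\mathcal S}
\newcommand{\LL}{\mathfrak L}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{center}
\LARGE Singular moduli associated with a quadratic extension of mixed signature.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\tableofcontents

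\section{Introduction}

Let $F$ be a totally real field of degree $n\ge 2$, and let $K$ be a quadratic extension of $F$ that is neither totally real nor totally complex. Complex multiplication does not apply to $K$. However, $K$ still has fixed points in the upper half-plane $\HH$, on which the Hilbert modular group acts with dense orbits. At these points one can evaluate cocycles of the group in place of modular functions.

We have two aims. The first is to construct such cocycles with zeros and poles, as infinite Blaschke products. The second is to prove that the product of their absolute values over a genus of fixed points is an \emph{algebraic number}, and to factor that number.

\smallskip

Recall what happens over $\Q$. The CM values of quotients of $\eta$-functions give elliptic units, and Kronecker's limit formula relates them to $L$-functions. Modular functions with zeros in $\HH$ give many more algebraic numbers. Gross and Zagier \cite{GZ} factored the product of the differences $j(\tau_1)-j(\tau_2)$ over the CM points of coprime fundamental discriminants $d_1,d_2$. Its prime factors divide the positive integers $(d_1d_2-x^2)/4$.

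For $n\geq 2$, Charollois \cite{Ch} developed the analogue of the first half of this picture. Take $n=2$. The generalized Dedekind sums of \cite{Ch} come from a cocycle $\Phi(A,z)$ of $SL_2(\OO_F)$ with values in functions on $\HH$. A matrix $A$ is \emph{quasi-elliptic} if it is hyperbolic at one real place and elliptic at the other. The value of $\Phi(A,\cdot)$ at its elliptic fixed point is then essentially the derivative at $s=0$ of an $L$-function of the field $K=F(A)$. Stark's conjecture predicts that this derivative is a rational multiple of the logarithm of the absolute value of a unit.

We develop the second half. A trace-zero matrix $x$ of suitable signature has a fixed point $z_x\in\HH$ at the first place and an oriented axis at the second. Let $D$ be a special divisor, which assigns multiplicities $D(x)$ to such matrices (Definition \ref{defdiv}). We put
\[
\Phi_D(A,z)=\sum_x D(x)\;x\cdot(A^{-1}p,p)\;\log\left|\frac{z-z_x}{z-\bar z_x}\right|,
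\]
where $x\cdot(A^{-1}p,p)$ is the intersection number of the axis of $x$ with a path from $A^{-1}p$ to $p$. Theorem \ref{thcocycle} shows that this series converges and defines a cocycle. We regard the numbers $\exp\Phi_D(A,\omega)$, with $\omega$ the fixed point of $A$, as absolute values of singular moduli of $K$. Similar invariants $\Psi_D$ exist in every degree and for every mixed signature.

Our main result is Theorem \ref{thmain}. Suppose that $D$ satisfies Borcherds' criterion for being principal. Let $\psi$ be a genus character of $K$ that is odd at the real places; the other genus characters give zero. Then
\[
\sum_t\psi(t)\Psi_D(t)=\log|\alpha|,
\]
where $t$ runs over a class group and $\alpha$ is a rational power of an element of a second quadratic extension $K'/F$ attached to $\psi$. Outside the primes of bad level, the valuations of $\alpha$ are given by a finite formula of Gross--Zagier type. It follows that products over a genus are algebraic and obey a reciprocity law. When there is one class per genus, each value is algebraic (Corollary \ref{corgenus}). The numbers obtained from a given $K$ generate a group of infinite rank (Proposition \ref{proprank}).

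The proof uses no Shimura variety. The sum above is a series in the coefficients of a weight one theta series of $K$. This theta series also comes from $K'$, by a coincidence that goes back to Hecke \cite{He}. For $K'$, the same series runs over the common perpendiculars between two totally geodesic cycles in a compact manifold. We evaluate it by a signed, higher rank form of Basmajian's identity \cite{Ba}.

\smallskip

Our cocycles are archimedean counterparts of the $p$-adic cocycles of Darmon and Vonk \cite{DV}, generalized in \cite{GMX,DGL}. Sums over the geodesics that cross a path appear earlier in \cite{DIT}. Over $\Q$, Li \cite{Li} proved algebraicity and factorization theorems for averages of higher Green functions at CM points, and Charollois and Li \cite{CL} obtained logarithms of real quadratic numbers from Hecke's indefinite theta series. These are the closest precedents for the role of $K'$ here. For fields of mixed signature, the archimedean invariants of \cite{Ch,CD} come from Eisenstein series and have no poles in $\HH$. We know of no earlier algebraicity theorem for archimedean cocycles with poles at such points.

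We do not prove Stark's conjecture. Characters of order greater than two are not treated, and neither are the complex arguments of the values. The last section discusses these questions.

\section{Cocycles with poles.}

Fix a real place $v$ of $F$ and a nonempty set $\Sigma$ of other real places. Let $B$ be a quaternion algebra over $F$ whose split real places are exactly $v$ and those in $\Sigma$. The matrix algebra is allowed when these are all the real places. Congruence subgroups $\Gamma$ of the norm one group $B^1(F)$ are irreducible lattices in $G=SL_2(\R)\times SL_2(\R)^\Sigma$.

Let $V$ be the space of elements of trace zero, on which $B^1$ acts by conjugation. Give it the form $Q=\delta\,\mathrm{Nrd}$, where $\delta\in F^\times$ is negative exactly at $\Sigma$, and put $(x,y)=Q(x+y)-Q(x)-Q(y)$. The signature is $(1,2)$ at $v$, $(2,1)$ at $\Sigma$, and $(3,0)$ elsewhere.

We identify $\HH$ with the set of positive lines in $V_v$. At a place $w$ of signature $(2,1)$, the hyperbolic plane $\HH_w$ is one sheet of $\{Q=-1\}$. Thus a vector $x$ with $Q(x)\gg0$ (totally positive) defines a point $z_x\in\HH$ and a geodesic $x^\perp$ in each $\HH_w$.

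\subsection{Special divisors.}

Write $\A_f$ for the finite adeles of $F$. For a quadratic space $Y$ over $F$, let $\Sch(Y)$ be the space of locally constant, compactly supported functions on $Y\otimes\A_f$.

Consider the group of pairs $(\gamma,j)$, where $\gamma\in SL_2(\OO_F)$ and $j$ is a holomorphic square root of $\prod_u(c_u\tau_u+d_u)$ on $\HH^n$. It acts on $\Sch(Y)$ by the Weil representation $\omega_Y$ (see \cite{Br}). This action commutes with $O(Y)(\A_f)$ and takes orthogonal sums to tensor products. In even dimension it is the restriction of the Weil representation of $SL_2(\A_f)$. It is normalized so that a theta series whose archimedean Schwartz function has parallel weight $k/2$ satisfies
\begin{equation}\label{modular}
g(\gamma\tau,\omega_Y(\gamma,j)\varphi)=j(\tau)^k g(\tau,\varphi).
\end{equation}
For $Y$ ternary, let $M(Y)$ be the space of families of holomorphic functions
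\[
g(\tau,\varphi)=\sum_{m\gg0}a_m(g,\varphi)q^m,\qquad q^m=e^{2\pi i\sum_u m_u\tau_u},
\]
that are linear in $\varphi\in\Sch(Y)$ and satisfy \eqref{modular} with $k=3$.

\begin{defi}\label{defdiv}
A \emph{special divisor} on $Y$ is a family $D=(\varphi_m)_{m\gg0}$ in $\Sch(Y)$ with only finitely many nonzero members. For $x\in Y$ put $D(x)=\varphi_{Q(x)}(x)$ if $Q(x)\gg0$, and $D(x)=0$ otherwise. The divisor is \emph{rational} if the $\varphi_m$ take rational values. It is \emph{principal} if
\[
\sum_m a_m(g,\varphi_m)=0\qquad\text{for all }g\in M(Y).
\]
\end{defi}

This condition is modelled on Borcherds' criterion \cite{Bo,Br}. For fixed $\varphi$, it imposes only finitely many linear conditions on rational numbers $c_m$ with $\varphi_m=c_m\varphi$:

\begin{lem}\label{lemmany}
For fixed $\varphi$, the linear forms $g\mapsto a_m(g,\varphi)$ span a finite-dimensional $\Q$-vector space.
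\end{lem}

\begin{proof}
Put $\theta=\sum_{x\in\OO_F}q^{x^2}$. Then $\theta\, g(\cdot,\varphi)$ is a Hilbert modular form of weight $2$ for a principal congruence subgroup independent of $g$. The space of such forms has a finite basis with Fourier coefficients in a number field \cite{Sh}. The formal series $\theta^{-1}$ has integer coefficients, and the lemma follows.
\end{proof}

\subsection{The function $\Phi_D$.}

Let $D$ be a special divisor on $V$, and let $\Gamma$ be a congruence subgroup fixing each $\varphi_m$. The function $D(x)$ is supported on finitely many $\Gamma$-orbits.

Put $Y_m=\prod_{w\in\Sigma}\{x\in V_w:Q(x)=m_w\}$. Call a function $f$ on $Y_m$ \emph{admissible} if it is bounded, compactly supported, of integral zero, and its oscillation on balls of radius $\varepsilon$ has integral $O(\varepsilon^{1/2})$.

\begin{lem}\label{lemcount}
Let $f$ be admissible on each $Y_m$ with $\varphi_m\neq0$. There is $\kappa>0$ such that
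\[
\sum_{\dist(z,z_x)\le R}D(x)f(x)=O(e^{(1-\kappa)R}),
\]
locally uniformly in $z$. The sum of the absolute values is $O(e^R)$.
\end{lem}

\begin{proof}
We use the method of \cite{DRS}. It suffices to treat one orbit $\Gamma x$. The stabilizer $\Gamma_x$ is discrete in $G_\Sigma=SL_2(\R)^\Sigma$ and cocompact in the stabilizer of $x$ there. Choose a smooth $b\ge0$ on $G_\Sigma$, with support proper over $G_\Sigma/\Gamma_x$, such that $\sum_{\gamma\in\Gamma_x}b(g\gamma)=1$. Our sum is $\sum_{\gamma\in\Gamma}f_R(\gamma)$, where
\[
f_R(g)=\mathbf 1_{\dist(z,g_vz_x)\le R}\;f(g_\Sigma x)\,b(g_\Sigma).
\]
The last two factors form a compactly supported function of integral zero. A packing argument gives the bound $O(e^R)$.

Let $f_R^+$ and $f_R^-$ be the supremum and infimum of $f_R$ under left and right translations of size $\varepsilon$. Their integrals are $O(\varepsilon^{1/2}e^R)$. Let $\phi$ be the function on $\Gamma\backslash G$ obtained from a smooth bump of mass one supported in the $\varepsilon$-ball. By unfolding, our sum lies between the two integrals
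\[
\int_G f_R^\pm(g)\langle g\phi,\phi\rangle\,dg .
\]
Since $\Gamma$ is a congruence group, the $v$-factor of $G$ has a spectral gap on the functions of mean zero \cite{JL,GJ}. Hence there are $0<\vartheta<1$ and $c>0$ with
\[
\langle g\phi,\phi\rangle=\vol(\Gamma\backslash G)^{-1}+O\big(\varepsilon^{-c}e^{-\vartheta\dist(i,g_vi)}\big).
\]
Both integrals are therefore $O(\varepsilon^{1/2}e^R+\varepsilon^{-c}e^{(1-\vartheta)R})$. Take $\varepsilon$ to be a small power of $e^{-R}$.
\end{proof}

For the next theorem only, suppose $\Sigma=\{w\}$. For $p,p'\in\HH_w$ put $x\cdot(p,p')=\frac12\big(\sgn(x,p')-\sgn(x,p)\big)$ and
\[
\Phi_D(p,p';z)=\lim_{R\to\infty}\sum_{\dist(z,z_x)\le R}D(x)\;x\cdot(p,p')\,\log\left|\frac{z-z_x}{z-\bar z_x}\right| .
\]

\begin{theo}\label{thcocycle}
This limit exists and is harmonic in $z$, apart from the logarithmic singularities of its terms, which form a discrete set. For fixed $p$, the function $\Phi_D(A,z)=\Phi_D(A^{-1}p,p;z)$ satisfies
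\[
\Phi_D(AA',z)=\Phi_D(A,A'z)+\Phi_D(A',z)\qquad(A,A'\in\Gamma).
\]
Changing $p$ changes this cocycle by a coboundary.
\end{theo}

\begin{proof}
The function $x\cdot(p,p')$ is odd, is supported on the geodesics that meet a compact segment, and jumps only along smooth curves. It is thus admissible.

Let $k_s(\rho)=Q_{s-1}(\cosh\rho)$, with $Q_{s-1}$ the Legendre function of the second kind. The logarithm in the series is $-k_1(\dist(z,z_x))$. Replace $k_1$ by $k_s$. For $s>1$ the series converges absolutely to an eigenfunction of the Laplacian with eigenvalue $s(s-1)$. Both $k_s$ and $k_s'$ are $O(e^{-\rho})$, uniformly for $1\le s\le2$ and $\rho\ge1$. By Lemma \ref{lemcount} and partial summation, the tail beyond $R$ is $O(e^{-\kappa R})$, uniformly in $s$ and locally uniformly in $z$. Letting $s\to1$ proves the first assertion.

The others follow from additivity in $(p,p')$ and from the identity $\Phi_D(Ap,Ap';Az)=\Phi_D(p,p';z)$.
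\end{proof}

\noindent Remark: if $D$ is integer-valued and $p$ lies on none of its geodesics, then $\Phi_D(A,z)=\log|J_A(z)|$ for a meromorphic function $J_A$ on $\HH$. It is unique up to a constant of modulus one.

\subsection{The class invariants $\Psi_D$.}

We return to a general $\Sigma$. Fix $e\in V$ with $Q(e)\gg0$. The field $K=F(e)\subset B$ is real exactly above $\Sigma$. Every quadratic extension of mixed signature arises in this way for a suitable choice of the data.

Write $V=P\oplus W$ with $P=Fe$ and $W=e^\perp$, and decompose vectors as $x=x_0+y$. We identify $W$ with $(K,aN)$, where $N(y)=y\bar y$ and $a\in F^\times$ is negative at $v$ only. The torus $T=\ker N$ acts on $W$ by multiplication and trivially on $P$. From now on we assume that
\begin{equation}\label{disjoint}
\varphi_m=0\quad\text{for } m\in Q(P).
\end{equation}
This says that the poles of $D$ belong to fields other than $K$.

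Choose an embedding $y\mapsto y_w$ of $K$ above each $w\in\Sigma$. Put $\sigma(y)=\prod_{w}\sgn y_w$ if $N(y)$ is positive at every $w\in\Sigma$, and $\sigma(y)=0$ otherwise. Up to a fixed sign, $\sigma(y)$ is the intersection number of the flats $\prod_w x^\perp$ and $\prod_w e^\perp$; see \eqref{hformula} below. The distance $\rho(x)=\dist(z_e,z_x)$ is given by
\begin{equation}\label{rho}
\cosh^2\rho(x)=Q(x_0)_v/Q(x)_v .
\end{equation}

Let $U$ be the stabilizer of all the $\varphi_m$ in the maximal compact subgroup of $T(\A_f)$. Let $T(F)^+$ consist of the elements positive at all real places of $K$. Put
\[
\Lambda=T(F)^+\cap U,\qquad C=T(\A_f)/T(F)^+U .
\]
The group $C$ is finite. By Dirichlet's theorem, the logarithms of the elements of $\Lambda$ form a lattice in $\R^\Sigma$. For $t\in T(\A_f)$ write $D^t=(\varphi_m\circ t)$.

\begin{defi}
For $t\in C$ and a character $\psi$ of $C$, set
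\[
\Psi_D(t)=\lim_{R\to\infty}\sum_{\substack{x\in\Lambda\backslash V\\ \rho(x)\le R}}D^t(x)\,\sigma(y)\log\tanh\frac{\rho(x)}2,
\qquad
\Psi_D(\psi)=\sum_{t\in C}\psi(t)\Psi_D(t).
\]
\end{defi}

To see that the limit exists, represent each orbit by the vector whose flat crosses $\prod_w e^\perp\simeq\R^\Sigma$ in a fixed fundamental parallelepiped for $\Lambda$. Let $f$ be $\sigma(y)$ times the indicator function of this condition. It has compact support and is odd in each $x_w$. The vectors with a crossing angle below $\varepsilon^{1/2}$ have measure $O(\varepsilon^{1/2})$. For the others, a displacement of size $\varepsilon$ moves the crossing point by $O(\varepsilon^{1/2})$. So $f$ is admissible, and
\begin{equation}\label{saving}
\sum_{x\in\Lambda\backslash V,\ \rho(x)\le R}D^t(x)\sigma(y)=O(e^{(1-\kappa)R}).
\end{equation}
Partial summation now gives convergence.

\smallskip
\noindent Remarks:

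1) Suppose $\Sigma=\{w\}$, and let $A\in\Gamma\cap K$ have infinite order. It acts on $W$ by $A^2\in\Lambda$. Take $p$ on $e^\perp$ and sum over the orbits of $A$. The intersection numbers telescope, and
\[
\Phi_D(A,z_e)=\pm[\Lambda:\langle A^2\rangle]\,\Psi_D(1).
\]

2) A \emph{genus} is a coset of $C^2$. If $t=k^2$ with $k\in T(\A_f)\subset B^1(\A_f)$, then $t$ acts on $V$ as conjugation by $k$. By strong approximation, $D^t(x)=D(\gamma x\gamma^{-1})$ for some $\gamma\in B^1(F)$. So the numbers $\Psi_D(t)$, $t\in C^2$, are the invariants of the single divisor $D$ at finitely many points $\gamma z_e$.

3) For $\tau\in T(F)$ we have $\Psi_D(\tau t)=\sigma(\tau)\Psi_D(t)$. Hence $\Psi_D(\psi)=0$ unless $\psi=\sigma$ on $T(F)$. We call such characters \emph{odd}. They extend to characters of $T(\A)/T(F)$ that are the sign character at each $w\in\Sigma$ and trivial at the other real places.

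\section{Algebraicity and factorization of the special values.}

In this section $D$ is rational and principal, and $\psi$ is an odd quadratic character.

\subsection{The field $K'$ associated with a genus character.}

The character $k\mapsto\psi(k/\bar k)$ of the idele classes of $K$ is trivial on the kernel of the norm and on the ideles of $F$. So it equals $\eta'\circ N$ for a quadratic character $\eta'$ of $F$. We may multiply $\eta'$ by the character $\eta$ of $K/F$, and we normalize it to be trivial at $v$.

Let $K'/F$ be the quadratic extension defined by $\eta'$. Let $T'$ be its norm one torus and $\Sigma'$ the set of real places of $F$ that split in it. Then $v\in\Sigma'$. Since $\psi$ is odd, $\Sigma'\cap\Sigma=\emptyset$.

By Tate's theorem \cite[\S6]{Se}, the embedding of the four-group $\mathrm{Gal}(KK'/F)$ in $PGL_2(\C)$ lifts to a Galois representation $\xi$ with finite image. It is induced from both fields:
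\[
\xi=\mathrm{Ind}_K^F\chi=\mathrm{Ind}_{K'}^F\chi',\qquad
\chi(k/\bar k)=\eta'(Nk),\qquad \chi'(k/\bar k)=\eta(Nk).
\]
Here $\chi$ and $\chi'$ are idele class characters of finite order. Thus $\chi|_T=\psi$, and $\psi'=\chi'|_{T'}$ is quadratic.

Above each $w\in\Sigma$, the character $\chi$ is nontrivial at exactly one place. The same holds for $\chi'$ above each $u\in\Sigma'$, and we write $y\mapsto y_u$ for the corresponding embedding of $K'$. For $y\in K'^\times$ put $\sigma'(y)=\prod_{u\in\Sigma'}\sgn y_u$ if $N(y)$ is positive at every real place \emph{other than $v$}, and $\sigma'(y)=0$ otherwise. Where they are nonzero, $\sigma$ and $\sigma'$ agree with the finite parts of $\chi$ and $\chi'$.

Fix a finite set $S$ of primes of $F$ with the following properties. Outside $S$, the field $F$ and the representation $\xi$ are unramified, and $2$, $a$, $Q(e)$ are units. Moreover each $\varphi_m$ is the product of a function at $S$ and of the characteristic functions of $\OO_\ell e\oplus\OO_{K,\ell}$ for $\ell\notin S$.

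Choose product Haar measures on $T(\A_f)$ and $T'(\A_f)$ for which the maximal compact subgroups outside $S$ have volume one, and $\vol(U)=2^{|\Sigma|}$. For $x_0\in P$ and $\nu=m-Q(x_0)\neq0$, define
\begin{equation}\label{defc}
c(m,x_0)=\int_{\{y\in K\otimes\A_f\,:\,aN(y)=\nu\}}\varphi_m(x_0+y)\chi(y)\,dy .
\end{equation}
The domain is empty or is a single orbit of $T(\A_f)$. For $\ell\notin S$, let $c^{(\ell)}(m,x_0)$ be the same expression with the local integral over $y_\ell$ omitted.

Suppose $\nu$ is negative at $v$ only. By Hasse's norm theorem, $\nu$ is represented by $W$ as soon as the domain is nonempty. Since $[T(F):T(F)^+]=2^{|\Sigma|}$, unfolding gives
\begin{equation}\label{unfold}
c(m,x_0)=\frac{\vol(U)}{2^{|\Sigma|}}\sum_{t\in C}\psi(t)\sum_{\substack{y\in\Lambda\backslash W\\ Q(y)=\nu}}D^t(x_0+y)\sigma(y).
\end{equation}
In particular this number is rational.

Now consider a special divisor $D'=(\varphi_m')$ on a space
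\[
V'=P\oplus(K',a'N),\qquad a'\gg0 .
\]
Define $c'(m,x_0)$, $U'$, $\Lambda'$ and $C'$ as above, shrinking $U'$ so that $\psi'$ is trivial on it. The primed version of \eqref{unfold} holds whenever $\nu$ is positive at all real places other than $v$.

\begin{lem}\label{lemtransfer}
There are finitely many triples $(V',D',h)$ with the properties below. Here $h$ is a finite idele of $K'$, and $D'$ is a principal divisor on $V'$ satisfying \eqref{disjoint}, not necessarily rational. Let $\nu=m-Q(x_0)$ be positive at all real places other than $v$.
\begin{enumerate}
\item The sum of the $c'(m,x_0)$ over the triples is $c(m,x_0)$.
\item Let $\ell\notin S$ split as $\LL\bar\LL$ in $K'$, and put $k=\ord_\ell\nu$. Insert the factor $\ord_\LL(hy/\overline{hy})$ in each integral $c'(m,x_0)$. The sum then becomes
\[
(k+1)\,\chi'(\LL)^k\,c^{(\ell)}(m,x_0)
\]
if $\ell$ is inert in $K$ and $k$ is odd and positive, and it becomes $0$ otherwise. Here $\chi'(\LL)$ is the value of $\chi'$ on a uniformizer at $\LL$.
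\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell$ be a prime, $b\in F_\ell^\times$, and $\phi$ a Schwartz function on $(K_\ell,bN)$. Put
\[
I_b(\phi,\nu)=\int_{bN(y)=\nu}\phi(y)\chi(y)\,dy .
\]
With $\omega_b$ the local Weil representation, define a function on $GL_2(F_\ell)$ by
\[
\begin{pmatrix}\nu&0\\0&1\end{pmatrix}g\longmapsto|\nu|^{1/2}I_b(\omega_b(g)\phi,\nu),\qquad g\in SL_2(F_\ell).
\]
We use the following results of Jacquet and Langlands \cite[\S\S3, 4, 12]{JL}. As $\phi$ varies and $b$ runs over representatives modulo norms, these functions span the Whittaker model of the representation $\pi(\chi_\ell)$. This representation depends only on the induced representation $\xi_\ell$. Therefore $(K'_\ell,\chi'_\ell)$ gives the same space of functions.

Smooth representations of $SL_2(\OO_\ell)$ are semisimple, so equivariant maps lift along equivariant surjections. For $\ell\in S$ we thus get $SL_2(\OO_\ell)$-equivariant maps $\iota_b$, from Schwartz functions on $(K_\ell,aN)$ to those on $(K'_\ell,bN)$, such that
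\[
I_a(\phi,\nu)=\sum_{b\in F_\ell^\times/NK_\ell'^\times}I'_b(\iota_b\phi,\nu)\qquad(\nu\in F_\ell^\times).
\]
Outside $S$ take $b=1$. Project equivariantly onto the line spanned by the characteristic function of $\prod_{\ell\notin S}\OO_{K,\ell}$, and send this function to that of $\prod_{\ell\notin S}\OO_{K',\ell}$. The local integrals agree, since both are coefficients of the Euler factor of $L(s,\xi)$. Taking tensor products gives maps $\iota_b$ indexed by finitely many finite ideles $b$.

Discard $b$ unless $bN(K'\otimes\A_f)^\times$ contains an element of $F^\times$ that is positive away from $v$. The discarded terms contribute nothing. For the others, since $v$ splits in $K'$, we can write $a'=bN(h)$ with $a'\in F$ totally positive. The map $y\mapsto hy$ is an isometry from $a'N$ to $bN$. Put
\[
\varphi_m'(x_0+y)=\chi'(h)\,\big((1\otimes\iota_b)\varphi_m\big)(x_0+hy).
\]
This transformation intertwines $\omega_V$ and $\omega_{V'}$. It therefore pulls $M(V')$ back into $M(V)$, and $D'$ is principal. Assertion 1 holds by construction.

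For assertion 2, the primes other than $\ell$ contribute $c^{(\ell)}(m,x_0)$. The prime $\ell$ contributes
\[
\sum_{\substack{i+j=k\\ i,j\geq 0}}(i-j)\chi'(\LL)^i\chi'(\bar\LL)^j=\chi'(\LL)^k\sum_{j=0}^k(k-2j)\eta(\ell)^j .
\]
The last sum is $k+1$ if $\eta(\ell)=-1$ and $k$ is odd and positive. Otherwise it is $0$.
\end{proof}

\subsection{A signed Basmajian identity.}\label{secbas}

Let $D'$ be a special divisor on $V'$ satisfying \eqref{disjoint}. The space $V'$ has signature $(2,1)$ at $\Sigma'$ and is definite at the other real places. It is anisotropic because $\Sigma\ne\emptyset$.

Let $\Gamma'$ be a torsion-free congruence subgroup of $\mathrm{Spin}(V')(F)$ fixing the $\varphi'_m$. It is an irreducible cocompact lattice in $G'=SL_2(\R)^{\Sigma'}$. Put $X=\Gamma'\backslash\prod_{u\in\Sigma'}\HH_u$.

For $Q(x)\gg0$ let $h_u(x,p)=(x,p_u)/2\sqrt{Q(x)_u}$. This is the hyperbolic sine of the signed distance from $p_u$ to $x^\perp$. Let $H$ be a smooth, odd, nondecreasing function equal to $\frac12$ on $[c_0,\infty)$, where $0<c_0\le1$. Order $\Sigma'$ with $v$ first, and consider the locally finite sum
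\[
\Omega(D')=\sum_{x\in V'}D'(x)\bigwedge_{u\in\Sigma'}dH(h_u(x,p)).
\]
It is a closed form on $X$. Each wedge product is a Thom form of the flat $\prod_u x^\perp$. So the class of $\Omega(D')$ is independent of $H$, and it is rational if $D'$ is.

The next lemma is a case of the theory of Shintani and Kudla--Millson \cite{KM}. We recall its proof.

\begin{lem}\label{lemKM}
If $D'$ is principal, then $\Omega(D')$ is exact.
\end{lem}

\begin{proof}
Let $E(t)=\int_0^te^{-\pi s^2}ds$. For $\Gamma'$-invariant $\varphi$, consider the closed form
\[
\Theta(\tau,\varphi)=\sum_{x\in V'}\varphi(x)\,q^{Q(x)}\bigwedge_{u\in\Sigma'}dE\big(\sqrt{\operatorname{Im}\tau_u}\,(x,p_u)\big).
\]
At $u\in\Sigma'$ its Schwartz function is the Gaussian attached to $p_u$ times a linear form on the positive plane. This has weight $\frac12+1$. At the other places it is the Gaussian of a definite ternary form. Hence $\Theta$ satisfies \eqref{modular} with $k=3$.

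Consider the terms with $Q(x)=m$. If $m\gg0$, replace the functions $E$ by the functions $H$, one place at a time. Their difference has Gaussian decay, so each step changes the sum by an exact form on $X$. If $m_u<0$ for some $u$, then $(x,p_u)$ has constant sign. Subtracting half that sign from $E$ shows in the same way that the sum is exact. The term $x=0$ vanishes.

Therefore the period of $\Theta$ over any cycle is a holomorphic series over $m\gg0$, whose coefficients are the periods of the corresponding forms $\Omega$. Extend it to all $\varphi$ by first averaging over the closure of $\Gamma'$. We obtain an element of $M(V')$. Since $D'$ is principal, all periods of $\Omega(D')$ vanish.
\end{proof}

For $r,\rho>0$ put
\[
\lambda_r(\rho)=\frac12\int_\R\Big(\tfrac12+H(\sinh r\cosh\rho-\cosh r\sinh\rho\cosh s)\Big)ds .
\]
As $r\to\infty$, the integrand tends to the indicator function of $\cosh s<\coth\rho$. Thus
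\begin{equation}\label{lambdalim}
\lim_{r\to\infty}\lambda_r(\rho)=-\log\tanh(\rho/2).
\end{equation}
The argument of $H$ decreases with $\rho$. The integrand vanishes unless $r>\rho-1$ and $\cosh s<\coth\rho+(\cosh r\sinh\rho)^{-1}$. For $\rho\ge1$ this last bound is $1+O(e^{-2\rho})$. Hence, uniformly in $r$,
\begin{equation}\label{lambdabound}
\lambda_r\text{ is nonincreasing, and }0\le\lambda_r(\rho)\le \mathrm{const}\cdot e^{-\rho}\text{ for }\rho\ge1 .
\end{equation}
For $x=x_0+y\in V'$ with $Q(x)\gg0$ and $Q(y)_v<0$, define $\rho(x)$ by \eqref{rho}. It is now the distance between the disjoint geodesics $x^\perp$ and $e^\perp$ of $\HH_v$.

\begin{prop}\label{propbas}
Suppose that $D'$ is rational and $\Omega(D')$ is exact. Let $\mathcal X$ be a set of representatives modulo $\Lambda'$ of the vectors with $D'(x)\ne0$ and $Q(y)\gg0$. It is finite, and
\begin{equation}\label{degree}
\sum_{x\in\mathcal X}D'(x)\sigma'(y)=0 .
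\end{equation}
If $c_0$ is small enough, there is $\epsilon\in\Lambda'\otimes\Q$ such that
\[
\lim_{r\to\infty}\sum_{\substack{x\in\Lambda'\backslash V'\\ Q(y)_v<0}}D'(x)\sigma'(y)\lambda_r(\rho(x))
=\frac12\sum_{x\in\mathcal X}D'(x)\sigma'(y)\log\left|\frac{y_v}{\bar y_v}\right|+\log\epsilon_v .
\]
\end{prop}

\begin{proof}
We may replace $\Lambda'$ by a subgroup of finite index that lifts to $\Gamma'$. Write $\Omega=\Omega(D')$.

\smallskip
\emph{Step 1: coordinates.} On $K'_u$ use the coordinates $(y_u,\bar y_u)$. Choose the sheet $\HH_u$ containing the geodesic
\[
p_u(s)=(a'_u)^{-1/2}\big(\exp(s),-\exp(-s)\big),
\]
which is $e^\perp$ parametrized by arc length. The group $\Lambda'$ acts on the flat $\R^{\Sigma'}$ by translation by its logarithms, and the quotient is a compact torus $\mathbb T$. Put $s_u(x)=\frac12\log|y_u/\bar y_u|$. On the flat,
\begin{equation}\label{hformula}
h_u=\sgn(y_u)\left|\frac{Q(y)_u}{Q(x)_u}\right|^{1/2}\cdot
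\begin{cases}\ \ \sinh(s_u-s_u(x))&\text{if }Q(y)_u>0,\\ -\cosh(s_u-s_u(x))&\text{if }Q(y)_u<0.\end{cases}
\end{equation}
So the integral of $dH(h_u)$ along the geodesic is $\sgn y_u$ in the first case and $0$ in the second.

Modulo $\Lambda'$, only finitely many terms of $\Omega$ come within bounded distance of the flat. Choose a fundamental parallelepiped $\Pi$ with no crossing point $(s_u(x))_u$ on its boundary. Call the set where all $|h_u(x,p)|\le c_0$ the \emph{tube} of $x$. Take $c_0$ so small that, for $D'(x)\neq0$, the tube misses $\partial\Pi$, and misses the whole flat unless $Q(y)\gg0$.

\smallskip
\emph{Step 2: a rational primitive.} Write $\Omega=d\beta$, and let $X^\circ$ be the complement of these tubes in $X$. If a rational cycle in $X^\circ$ bounds in $X$, the period of $\beta$ over it is an intersection number, hence rational. So the period map of $\beta$ is rational on the kernel of $H_{|\Sigma'|-1}(X^\circ,\Q)\to H_{|\Sigma'|-1}(X,\Q)$. After adding a closed form on $X$, we may assume that all periods of $\beta$ in $X^\circ$ are rational.

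Let $i_r:\mathbb T\to X$ be the map obtained from the flat by replacing $p_v(s)$ with
\[
\cosh r\;p_v(s)+\sinh r\;e/\sqrt{Q(e)_v},
\]
and set
\[
M(r)=\int_{\mathbb T}ds_v\wedge i_r^*\beta .
\]

\emph{Step 3: the value at $r=0$.} Integrating $\Omega=d\beta$ over $\mathbb T$ gives \eqref{degree}. Next apply Stokes' formula to $s_v\beta$ on $\Pi$. A pair of opposite faces contributes $\pm\log\epsilon_{i,v}$, for a generator $\epsilon_i$ of $\Lambda'$, times a period of $\beta$ in $X^\circ$. By \eqref{hformula}, the term of $\Omega$ attached to a crossing vector $x$ has mass $D'(x)\sigma'(y)$ and is symmetric about the crossing point. Therefore, modulo the $\Q$-span $\mathcal L$ of the $\log\epsilon_{i,v}$,
\begin{equation}\label{M0}
M(0)\equiv-\int_\Pi s_v\Omega\equiv-\sum_{x\in\mathcal X}D'(x)\sigma'(y)s_v(x).
\end{equation}

\emph{Step 4: variation in $r$.} By Cartan's formula, $M'(r)$ is the integral of $ds_v$ wedged with the contraction of $\Omega$ by $\partial/\partial r$. Unfold the sum defining $\Omega$ and integrate in $r$. Writing $h_v(r)$ for the value of $h_v$ along $i_r$, we find that $M(r)+M(-r)-2M(0)$ equals
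\[
\sum_{x\in\Lambda'\backslash V'}D'(x)\prod_{u\ne v}\int_\R dH(h_u)\cdot\int_\R\big[H(h_v(r))+H(h_v(-r))-2H(h_v(0))\big]ds_v .
\]
The sum is finite, and
\[
h_v(r)=h_v(0)\cosh r\pm\big(Q(x_0)_v/Q(x)_v\big)^{1/2}\sinh r .
\]
Only vectors with $\sigma'(y)\neq0$ contribute. If $Q(y)_v>0$, the bracket is an odd, compactly supported function of $s_v-s_v(x)$, so its integral is zero. If $Q(y)_v<0$, then
\[
h_v(0)=-\sgn(y_v)\sinh\rho(x)\cosh(s_v-s_v(x)),\qquad \sinh\rho(x)>c_0 .
\]
Thus $H(h_v)$ equals $-\frac12\sgn y_v$ at $0$ and at one of $\pm r$, and the integral of the bracket is $2\sgn(y_v)\lambda_r(\rho(x))$. Hence
\begin{equation}\label{Mr}
\frac{M(r)+M(-r)}2-M(0)=\sum_{\substack{x\in\Lambda'\backslash V'\\ Q(y)_v<0}}D'(x)\sigma'(y)\lambda_r(\rho(x)).
\end{equation}

\emph{Step 5: the limit.} Let $a_s\in G'$ be translation along the flat. Let $g_r$ be the translation in the $v$-factor along the perpendicular to $e^\perp$ at $p_v(0)$. Let $\tilde\beta(g)$ be the value of $\beta$ on the images under $g$ of the vectors $\partial/\partial s_u$, $u\ne v$, at the origin of the flat. This is a continuous function on $\Gamma'\backslash G'$, and
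\[
M(r)=\int_{\mathbb T}\tilde\beta(a_sg_r)\,ds .
\]
These translates of $\mathbb T$ equidistribute as $r\to\pm\infty$, by the argument of \cite{EM}. Indeed, thicken $\mathbb T$ by a small neighbourhood of $1$ in the group generated by the $g_r$, the unipotent subgroup contracted by conjugation by $g_r^{-1}$, and the factors $u\ne v$. The thickened measure is absolutely continuous, so its translates equidistribute by Moore's mixing theorem. The neighbourhood stays small under conjugation by $g_r^{-1}$, and $\tilde\beta$ is uniformly continuous. So $M(r)$ tends to $\vol(\mathbb T)$ times the mean of $\tilde\beta$.

If $|\Sigma'|>1$, a half-turn in one factor $u\ne v$ changes the sign of $\tilde\beta$. The mean is then zero.

If $\Sigma'=\{v\}$, then $\vol(\mathbb T)\in\mathcal L$, and we show that the mean of the function $\beta$ is rational. Write
\[
\beta=\beta_0+\sum_xD'(x)\big(H(h_v)-\tfrac12\sgn h_v\big).
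\]
The sum has integral zero, by unfolding and reflection in each geodesic. The function $\beta_0$ is a rational constant on each region cut out by the geodesics. By Gauss--Bonnet, the area of a region is congruent modulo $\pi\mathbb Z$ to minus the sum of its angles. Near a vertex, $\beta_0$ is a rational constant plus an odd function. So the sum of the angles there, weighted by $\beta_0$, lies in $\pi\Q$. It follows that $\int_X\beta\in\pi\Q$, and the area of $X$ is in $\pi\Q$ as well.

In both cases the limit of $M(r)$ lies in $\mathcal L$. The proposition follows from \eqref{M0} and \eqref{Mr}.
\end{proof}

\subsection{Link between $\Psi_D(\psi)$ and the field $K'$.}

\begin{theo}\label{thmain}
Let $D$ be a rational principal divisor satisfying \eqref{disjoint}, and let $\psi$ be an odd quadratic character of $C$.
\begin{enumerate}
\item There is a unique $\alpha=\alpha(D,\psi)\in T'(F)\otimes\Q$ such that
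\[
\Psi_D(\psi)=\log|\alpha_v| .
\]
In particular $\exp\Psi_D(\psi)$ is algebraic.
\item Let $\LL$ be a prime of $K'$ above $\ell\notin S$. Then $\ord_\LL\alpha=0$ unless $\ell$ is split in $K'$ and inert in $K$. In that case
\begin{equation}\label{factor}
\ord_\LL\alpha=-\sum_{m,x_0}\frac{k+1}2\,\chi'(\LL)^k\,c^{(\ell)}(m,x_0).
\end{equation}
The sum is over the pairs for which $m-Q(x_0)$ is totally positive and $k=\ord_\ell(m-Q(x_0))$ is odd and positive. It has finitely many nonzero terms.
\end{enumerate}
\end{theo}

\begin{proof}
Uniqueness holds because $y\mapsto y_v$ is a real embedding.

Group the terms of $\Psi_D(\psi)$ according to $(m,x_0)$, using \eqref{unfold}. The distance $\rho$ depends only on this pair. We claim that
\begin{equation}\label{abel}
\Psi_D(\psi)=-\lim_{r\to\infty}\sum_{m,x_0}c(m,x_0)\lambda_r(\rho),
\end{equation}
where $m-Q(x_0)$ is negative at $v$ only. Apply Abel's inequality on each interval $j<\rho\le j+1$. By \eqref{saving} and \eqref{lambdabound}, the terms with $\rho>R$ contribute $O(e^{-\kappa R})$, uniformly in $r$. The claim then follows from \eqref{lambdalim}.

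Take the triples of Lemma \ref{lemtransfer}. Choose a $\Q$-linear map $\pr:\C\to\Q$ with $\pr(1)=1$, and for each triple put
\[
D''=\pr\circ\big(2^{-|\Sigma'|}\vol(U')\,D'\big).
\]
Each $D'^t$ is principal, because $t$ commutes with the Weil representation. So $\Omega(D'^t)$ is exact by Lemma \ref{lemKM}. Rational divisors have rational classes, so $\Omega(D''^t)$ is exact too. The coefficients in \eqref{abel} are rational. Applying $\pr$ to Lemma \ref{lemtransfer}.1 therefore gives
\[
c(m,x_0)=\sum_{(V',D',h)}\ \sum_{t\in C'}\psi'(t)\sum_{\substack{y\bmod\Lambda'\\ Q(y)=m-Q(x_0)}}D''^t(x_0+y)\sigma'(y).
\]
Insert this in \eqref{abel}. Apply Proposition \ref{propbas} to the finitely many $D''^t$, with one sufficiently small $c_0$. This proves assertion 1, with
\[
\alpha=\epsilon\prod_{(V',D',h)}\ \prod_{t\in C'}\ \prod_{x\in\mathcal X}(y/\bar y)^{-\frac12\psi'(t)D''^t(x)\sigma'(y)} .
\]
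Here $\mathcal X$ is the set attached to $D''^t$, and $\epsilon$ is a rational power of a unit of norm one.

Since $\alpha$ has norm one, $\ord_\LL\alpha=0$ unless $\ell$ splits in $K'$. Suppose that it does. For a fixed triple and a fixed representative $t$, the numbers $\ord_\LL(y/\bar y)$ and $\ord_\LL(hty/\overline{hty})$ differ by a constant. By \eqref{degree}, we may replace the first by the second when computing $\ord_\LL\alpha$. Fold the sums into integrals as in \eqref{unfold} and use Lemma \ref{lemtransfer}.2. We get $0$ if $\ell$ splits in $K$. If $\ell$ is inert in $K$, we get the image under $\pr$ of the right side of \eqref{factor}.

It remains to see that this right side is rational. Put $\nu=m-Q(x_0)$. Each nonzero term is a rational multiple of
\[
\zeta=\chi'(\LL)^k\prod_{\mathfrak p\ne\ell}\chi(y_{\mathfrak p}),\qquad\text{where } aN(y_{\mathfrak p})=\nu .
\]
Let $\mu=\eta\eta'\det\xi$. The restriction of $\chi$ to the ideles of $F$ is $\eta\det\xi$, so
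\[
\chi(y)^2=\chi(y\bar y)\chi(y/\bar y)=\mu(Ny).
\]
In the same way $\chi'^2=\mu\circ N$. Hence $\zeta^2$ is the finite part of $\mu$ at $\nu/a$. This number is negative at $v$ only, so $\zeta^2=\mu_v(-1)$. At $v$ the characters $\eta$ and $\det\xi$ are odd and $\eta'$ is even. Thus $\zeta=\pm1$.
\end{proof}

Let $L$ be the compositum of $K$ and of the fields $K'$ attached to the odd quadratic characters of $C$. It is an abelian extension of $K$. Embed it in $\C$ above $v$. For $t=k/\bar k$, let $\mathrm{rec}(t)\in\mathrm{Gal}(L/K)$ be the Artin symbol of $k$.

\begin{cor}[Reciprocity law]\label{corgenus}
There is $J\in L^\times\otimes\Q$ such that, for every $t\in C$,
\[
\prod_{t'\in tC^2}\exp\Psi_D(t')=\big|J^{\mathrm{rec}(t)}\big| .
\]
In particular, if $C$ has exponent two, every number $\exp\Psi_D(t)$ is algebraic.
\end{cor}

\begin{proof}
The logarithm of the left side is $[C:C^2]^{-1}\sum_\psi\psi(t)\Psi_D(\psi)$, summed over the odd quadratic characters. Regard each $K'$ as a subfield of $L\subset\C$ through $y\mapsto y_v$. The automorphism $\mathrm{rec}(t)$ is trivial on $K'$ exactly when $\eta'(Nk)=\psi(t)$ equals $1$. It therefore sends $\alpha(D,\psi)$ to $\alpha(D,\psi)^{\psi(t)}$. Take $J=\prod_\psi\alpha(D,\psi)^{1/[C:C^2]}$.
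\end{proof}

\subsection{Non-triviality and an example.}

We now show that the theorem produces many nontrivial numbers for every $K$, provided the level is suitably chosen.

\begin{prop}\label{proprank}
Fix $e$ and an odd quadratic character $\psi$ of $T(\A)/T(F)$. There is a rational-valued $\varphi\in\Sch(V)$ with the following properties. As $D=(c_m\varphi)$ runs over the rational principal divisors satisfying \eqref{disjoint}, the elements $\alpha(D,\psi)$ span an infinite-dimensional $\Q$-vector space. If $K$ has class number one, these divisors satisfy $\Psi_D(\psi)=|C|\,\Psi_D(1)$.
\end{prop}

\begin{proof}
Choose $S$ so that the conditions on $F$, $\xi$, $2$, $a$ and $Q(e)$ hold. For $\mathfrak p\in S$, take the characteristic function of a small neighbourhood of $1$ in $K_{\mathfrak p}$. Average it against $\psi$ over the maximal compact subgroup of $T(F_{\mathfrak p})$, and call the result $\phi_{\mathfrak p}$. Then $I_a(\phi_{\mathfrak p},\nu)\ne0$ for $\nu$ near $a$. For $\mathfrak p\notin S$, let $\phi_{\mathfrak p}$ be the characteristic function of $\OO_{K,\mathfrak p}$. Put $\varphi=\mathbf 1_{\widehat\OO_Fe}\otimes\bigotimes\phi_{\mathfrak p}$.

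By Lemma \ref{lemmany}, the forms $a_m(\cdot,\varphi)$ with $m\notin Q(P)$ are spanned over $\Q$ by finitely many of them, indexed by a set $M_0$.

By Chebotarev's theorem, infinitely many primes $\ell$ have a generator $\varpi$ that is close to $1$ at $S$ and negative at $v$ only. Such a prime is inert in $K$ and split in $K'$. Consider the totally positive $m$ for which $\ord_\ell m$ is odd and positive and $\prod_{\mathfrak p\ne\ell}I_a(\phi_{\mathfrak p},m)\neq0$. They lie in a lattice, and $a\varpi$ is one of them. Let $m_1$ be one of smallest trace. It is not in $Q(P)$, because its valuation at $\ell$ is odd.

Take $\ell$ prime to the finitely many totally positive numbers $m-Q(x_0)$ with $m\in M_0$ and $x_0\in\OO_Fe$. There is a rational principal divisor with $c_{m_1}=1$ and all other indices in $M_0$. By the minimality of $m_1$, the pair $(m_1,0)$ gives the only nonzero term of \eqref{factor}. So $\ord_\LL\alpha\ne0$. Infinitely many primes occur in this way, which proves the first assertion.

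If $K$ has class number one, Hilbert's Theorem 90 shows that $T(\A_f)$ is generated by $T(F)$ and its maximal compact subgroup. The function $\Psi_D(t)$ transforms by $\psi$ under both. This proves the second assertion.
\end{proof}

\noindent\textbf{Example.} We take the field and the matrix of \cite[\S3.4]{Ch}: $F=\Q(\sqrt7)$, $B=M_2(F)$ and
\[
A=\begin{pmatrix}-2-\sqrt7&1+\sqrt7\\3+\sqrt7&-2-\sqrt7\end{pmatrix}.
\]
This matrix is elliptic at the place $v$ where $\sqrt7$ is negative, and its fixed point there is $\omega=i\sqrt{2+\sqrt7}$. The field $K=F(\sqrt{-2+\sqrt7})$ has class number one. Choose $\psi$ so that $K'=F(\sqrt{2-\sqrt7})$. The image of $K'$ at $v$ is the real field $\Q(\sqrt{2+\sqrt7})$.

Charollois computes that the invariant of $A$ given by the cocycle without poles is the logarithm of a unit of this field. The divisors of Proposition \ref{proprank} are fixed by $A$. For each of them, the infinite product
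\[
\exp\Phi_D(A,\omega)=\prod_x\left|\frac{\omega-z_x}{\omega-\bar z_x}\right|^{D(x)\,x\cdot(A^{-1}p,p)}
\]
has a positive integral power in $\Q(\sqrt{2+\sqrt7})$. Infinitely many of these products are multiplicatively independent.

\section{Analogies with the conjectures of Stark and of Darmon--Vonk.}

The cocycle of \cite{Ch} plays the role of a modular unit, and the cocycles $\Phi_D$ play that of Borcherds products. Stark's conjecture and its refinement in \cite{CD} predict that the first gives units in class fields of $K$. By analogy with \cite{DV}, we expect the following for the second.

\begin{conj}
Let $D$ be a rational principal divisor satisfying \eqref{disjoint}. Let $H_C$ be the abelian extension of $K$ cut out by $k\mapsto k/\bar k\in C$, embedded in $\C$ above $v$. There is $J\in H_C^\times\otimes\Q$ such that $\exp\Psi_D(t)=|J^{\mathrm{rec}(t)}|$ for every $t\in C$, for one of the two normalizations of the Artin map.
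\end{conj}

Corollary \ref{corgenus} proves this conjecture when $C$ has exponent two. In general it proves the statement obtained by taking norms to the genus field. For the cocycle without poles, the genus case follows from the class number formula, as in \cite[\S3.4]{Ch}. No such formula is available for $\Phi_D$, and Proposition \ref{propbas} takes its place.

If $\psi$ has order greater than two, its weight one theta series comes from $K$ alone, so Lemma \ref{lemtransfer} has no counterpart. That case seems to need a new idea, as does Stark's conjecture for these fields. Over real quadratic fields, Radchenko and Wheeler \cite{RW} recently proved the algebraicity of the Stark--Shintani invariants by finding polynomial equations that they satisfy. We do not know such equations for the numbers $\exp\Psi_D(t)$.

\end{document}
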